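# The next-order term of the optimal Riesz energy on spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two-term expansion conjectured by Brauchart, Hardin and Saff for the optimal Riesz $s$-energy of $N$ points on $\mathbb S^d$. It holds for every $d\ge2$, throughout the conjectured range of $s$, with a power saving in the remainder. We also obtain the next-order term for the logarithmic energy and for $s=d$. In dimensions $2$, $8$ and $24$ we identify the constants and show that the remainder is smaller than both terms for all $s<d+1$.

## 1. Introduction

Let $d\ge 2$, $\omega=|\mathbb S^d|$ and $\omega'=|\mathbb S^{d-1}|$. For $s>0$, let $\mathcal E_s(N)$ be the minimum of $\sum_{i\ne j}|x_i-x_j|^{-s}$ over $N$ points of $\mathbb S^d$. For $-2<s<0$, let it be the maximum. Let $\mathcal E_{\log}(N)$ be the minimum for the kernel $-\log|x-y|$; we regard this as the case $s=0$.

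Let $V_s$ (for $s<d$) and $V_{\log}$ be the means of these kernels over $\mathbb S^d\times\mathbb S^d$. The formula
$$V_s=2^{d-s-1}\frac{\Gamma(\frac{d+1}2)\,\Gamma(\frac{d-s}2)}{\sqrt\pi\,\Gamma(d-\frac s2)}$$
defines $V_s$ for $d<s<d+2$ as well. Let $V^*$ be the constant term of its Laurent series at $s=d$.

Brauchart, Hardin and Saff [BHS, Conjecture 3] conjectured that
$$\mathcal E_s(N)=V_sN^2+C_{s,d}\,\omega^{-s/d}N^{1+s/d}+o(N^{1+s/d}),\qquad -2<s<d+2,\quad s\ne0,d, \tag{1}$$
with $C_{s,d}$ given by a lattice zeta function when $d=2,4,8,24$. For $d=2$ the conjecture goes back to [RSZ, KS], and $s=1$ is then Thomson's problem. They also asked whether $\mathcal E_{\log}$ has a linear term in every dimension, and conjectured an $N^2$ term for $s=d$ [BHS, Conjecture 5].

### Previous results

To my knowledge, the best previous results are these.

* **$-2<s<d$.** The order of the next term is known, by work of Beck, Wagner, Kuijlaars–Saff, Brauchart and others; see [BHS]. Beltrán, Giannitsi, Hardin and Matzke [BGHM] recently extended these two-sided bounds to homogeneous manifolds.
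* **Existence of the coefficient for $s<d$.** On spheres this was known only for the logarithmic energy on $\mathbb S^2$, by Bétermin and Sandier [BS]; the value in that case was determined in [O2]. Flat analogues are known for confined gases with $d-2\le s<d$ [PS1] and for tori with $0\le s<d$ [HSSS].
* **$s=d$.** The leading term is in [KS]. On $\mathbb S^2$, Steinerberger [St] proved the upper bound with the conjectured coefficient $-0.08576\ldots$ of $N^2$ and error $O(N^{11/6}\log N)$. The best lower bound, due to Brauchart, has coefficient $-0.10569\ldots$; see [St].
* **$s>d$.** Hardin and Saff [HS] proved the existence of the leading coefficient. This gives (1), but with no rate and with $V_sN^2$ hidden in the remainder.

### New results

**Theorem A.** *Let $d\ge2$ and $-2<s<d$. There are $C_{s,d}\in\mathbb R$ and $\delta=\delta(s,d)>0$ such that*
$$\mathcal E_s(N)=V_sN^2+C_{s,d}\,\omega^{-s/d}N^{1+s/d}+O(N^{1+s/d-\delta})\qquad(s\ne0),$$
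$$\mathcal E_{\log}(N)=V_{\log}N^2-\tfrac1dN\log(N/\omega)+C_{0,d}N+O(N^{1-\delta}).$$

**Theorem B.** *Let $d\ge 2$, $d\le s<d+2$ and $\theta=\min\{\frac23,\frac d{d+2}\}$. There is $C_{s,d}\in\mathbb R$ such that, for every $\varepsilon>0$,*
$$\mathcal E_s(N)=C_{s,d}\,\omega^{-s/d}N^{1+s/d}+V_sN^2+O(N^{1+(s-\theta)/d+\varepsilon})\qquad(s>d),$$
$$\mathcal E_d(N)=\frac{\omega'}{d\omega}N^2\log(N/\omega)+\Big(V^*+\frac{C_{d,d}}\omega\Big)N^2+O(N^{2-\theta/d+\varepsilon}).$$
*In particular, the remainder is $o(N^2)$ for $s<d+\theta$.*

For $d=2,8,24$, let $\Lambda$ be the triangular, $E_8$ or Leech lattice of covolume one. Let $\zeta_\Lambda(s)$ be the continuation of $\sum_{n\in\Lambda\setminus0}|n|^{-s}$, and let $\zeta^*(s)$ be the entire function $\zeta_\Lambda(s)-\omega'/(s-d)$.

**Theorem C.** *Let $d\in\{2,8,24\}$. Then $C_{s,d}=\zeta_\Lambda(s)$ for $s\neq 0,d$, while $C_{0,d}=\zeta_\Lambda'(0)$ and $C_{d,d}=\zeta^*(d)$. Moreover, Theorem B holds with $\theta=1$.*

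For example, on $\mathbb S^2$,
$$\mathcal E_1(N)=N^2-(1.1061\ldots)N^{3/2}+O(N^{3/2-\delta}),$$
$$\mathcal E_2(N)=\tfrac14N^2\log N-(0.08576\ldots)N^2+O(N^{3/2+\varepsilon}).$$
By Stolarsky's identity, the case $s=-1$ of Theorem A shows that $N^{1/2+1/(2d)}$ times the optimal $L^2$ cap discrepancy converges, as conjectured in [Br].

Theorems A and B use no information about the structure of optimal configurations. Theorem C uses the sharp Gaussian bounds stated in Section 5, which come from [CKMRV] for $d=8,24$ and from the preprint [O1] for $d=2$. We do not determine $C_{s,4}$, and we do not prove the much finer remainders proposed in [BHS] for $s=0$ and $s=d$.

### Method

The starting point is the idea of Kubin and Ponsiglione [KP], who studied hard spheres with attractive Riesz tails. They cut the system into mesoscopic cells, treat the optimal arrangement in a cell as unknown, and replace distant interactions by a continuum integral. For $d\le s<d+1$ they subtract a divergent bulk term, following [DNP], and a fractional perimeter remains. Here $V_sN^2$ plays the role of that perimeter.

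The model in [KP] discards short-range interactions when $s\ge d$, and they vanish in the limit when $s<d$. In our problem they determine $C_{s,d}$. We keep them by filling the cells independently with random configurations of exactly uniform mean density. The continuum replacement between cells is then exact in expectation.

We also borrow the Gaussian decomposition used in [PS2], the screening fluid of [LLS], pivotal sampling [DT], the positivity argument for random tilings in [GS], and the background-measure form of the linear programming bound [CdCI]. That dislocations relieve curvature is a familiar idea in physics [BNT].

## 2. Preliminaries

Constants $C,c>0$ may depend on $d,s,\varepsilon$, but constants in exponents depend only on $d$ and $s$. We take $\varepsilon$ small and $N$ large. Distances are Euclidean, point sets are identified with counting measures, and $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$.

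We work on the sphere $S_L$ of radius $L$ and volume $N=\omega L^d$, and put $S_\infty=\mathbb R^d$. The distance from a fixed point pushes the volume $dx$ forward to
$$\beta_L(dr)=\omega' r^{d-1}\Big(1-\frac{r^2}{4L^2}\Big)^{\frac{d-2}2}1_{r<2L}\,dr,\qquad 0\le\beta_\infty-\beta_L\le C\frac{r^2}{L^2}\beta_\infty. \tag{2}$$

A *process* on $S_L$, $L<\infty$, is the image of a fixed set of $N$ distinct points under a uniformly random orthogonal map. A process on $\mathbb R^d$ is a random locally finite set with isometry-invariant law, intensity one and locally finite second moments. A randomly moved lattice of covolume one is an example.

In both cases $\mathbb EX=dx$, and there is a measure $\rho_X$ on $(0,\infty)$ such that
$$\mathbb E\sum_{x\ne y\in X}F(x,y)=\int dx\int\rho_X(dr)\operatorname*{avg}_{|y-x|=r}F(x,y). \tag{3}$$

Put $g_a(r)=e^{-\pi r^2/a^2}$. For a finite signed measure $\nu$, let $\|\nu\|_a^2=\iint g_a(|x-y|)\,d\nu\,d\nu\ge0$. Define
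$$p_X(a)=\int g_a\,d\rho_X,\qquad v_X(a)=1+p_X(a)-\int g_a\,d\beta_L .$$
On the sphere, $v_X(a)=N^{-1}\|X-dx\|_a^2$. On $\mathbb R^d$, the spectral measure $\Sigma$ of $X$ [DV, §8.2] is positive, even and tempered, and
$$\mathbb E\Big|\int f\,d(X-dx)\Big|^2=\int|\hat f|^2d\Sigma,\qquad f(0)+\int f\,d\rho_X-\hat f(0)=\int\hat f\,d\Sigma \tag{4}$$
for Schwartz $f$, radial in the second identity. Hence $v_X(a)=\int a^de^{-\pi a^2|\xi|^2}d\Sigma(\xi)$. In both cases,
$$v_X(a)\ge0. \tag{5}$$

**Lemma 1 (charts).** *Let $1\le D\le cL$, $\tau=(D/L)^2$ and $z\in S_L$. There is a volume-preserving diffeomorphism $\Phi$ from $B_{10D}\subset\mathbb R^d$ onto a cap centred at $z=\Phi(0)$ such that:*

*(a) $|\Phi(x)-\Phi(y)|=(1+O(\tau))|x-y|$.*

*(b) If $|x|\le2D$ and $r\le3D$, a uniformly random point at distance $r$ from $\Phi(x)$ can be realized as $\Phi(x+ru+O(\tau r))$, with $u$ uniform on $\mathbb S^{d-1}$.*

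*Proof.* Take $\Phi(x)=L\Phi_1(x/L)$, where $\Phi_1$ is the radial volume-preserving (Lambert) chart of the unit sphere. It is smooth, and its pulled-back metric is even and equals $I$ at $0$. So $\Phi$ has metric $G=I+O(\tau)$ and Christoffel symbols $O(D/L^2)$. Chords and arcs differ by a factor $1+O(\tau)$, which gives (a). For (b), follow the geodesic from $x$ with initial velocity $G(x)^{-1/2}u$. ∎

## 3. Proof of Theorem A

Let $-2<s<d$ and
$$K(r)=\int_0^\infty\big(g_a(r)-1_{a>1}\big)\frac{da}{a^{s+1}}.$$
For $s\neq 0$ this equals $c_sr^{-s}-1/s$, where $c_s=\Gamma(s/2)/(2\pi^{s/2})$ has the sign of $s$. For $s=0$ it equals $K(1)-\log r$. For an $N$-point set $X\subset S_L$, put
$$W(X)=\frac1N\Big(\sum_{x\ne y\in X}K(|x-y|)-\iint_{S_L^2}K\Big)=\int_0^\infty\big(v_X(a)-1_{a<1}\big)\frac{da}{a^{s+1}} .$$
Its infimum is
$$w_N=\begin{cases}c_s\,\dfrac{\mathcal E_s(N)-V_sN^2}{NL^s}+\dfrac1s,&s\ne0,\\[2mm] \dfrac{\mathcal E_{\log}(N)-V_{\log}N^2}{N}+\log L-K(1),&s=0.\end{cases} \tag{6}$$
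We must show that $w_N$ converges at a polynomial rate.

For a process $Z$ on $\mathbb R^d$ and $R\ge1$, define
$$W_R(Z)=\int_0^R\big(v_Z(a)-1_{a<1}\big)\frac{da}{a^{s+1}},\qquad e(R)=\inf_ZW_R(Z).$$
We have $-1/(d-s)\le e(R)\le W_\infty(\mathbb Z^d)$, and the right side is finite by Poisson summation. We shall compare $w_N$ with $e(R)$.

For $0<\alpha\le1$, write
$$\|\nu\|_{>\alpha}^2=\int_\alpha^\infty\|\nu\|_a^2\frac{da}{a^{s+1}},\qquad K_\alpha=\int_0^\alpha g_a\frac{da}{a^{s+1}}\ge 0 .$$
Since $s>-2$, the first expression is a finite squared Hilbert norm on compactly supported measures of total mass zero. Also $\int_{\mathbb R^d}K_\alpha=\alpha^{d-s}/(d-s)$.

Suppose a random set $Y$ has exactly $|Q|$ points and $\mathbb EY=1_Q\,dx$. Expanding the square gives
$$\begin{aligned}J(Y)&:=\mathbb E\sum_{x\ne y\in Y}K-\iint_{Q^2}K\\&=\Big(\mathbb E\sum_{x\ne y\in Y}K_\alpha-\iint_{Q^2}K_\alpha\Big)+\mathbb E\|Y-1_Q\|_{>\alpha}^2-|Q|\int_\alpha^1\frac{da}{a^{s+1}}.\end{aligned} \tag{7}$$

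### 3.1 Rounding a measure to points

Fix $\sigma$ with $\max(0,-s)<\sigma<2$.

**Lemma 2.** *Let $\Omega$ be $S_L$ or a cube of side at least $1$ in $\mathbb R^d$. Let $\lambda=\sum t_i\delta_{x_i}+f\,dx$ be a positive measure on $\Omega$ of integer mass, with finitely many distinct $x_i$ and $0\le t_i\le1$. Put $M=\sum t_i(1-t_i)+\int f$. There is a random set $Y$ of exactly $\lambda(\Omega)$ points with $\mathbb EY=\lambda$ such that:*

*(i) $\mathbb E\sum_{x\ne y\in Y}F(x,y)\le\iint_{x\ne y}F\,d\lambda\,d\lambda$ for all $F\ge0$.*

*(ii) $\mathbb E\|Y-\lambda\|_{>\alpha}^2\le C\alpha^{-d}\eta^{-\sigma/d}(M+\eta|\Omega|)$ for all $\alpha,\eta\in(0,1]$.*

*Proof.* Subdivide an ambient cube containing $\Omega$, of side comparable to its diameter, dyadically down to unit cubes. Split $f\,dx$ into finitely many pieces of mass at most one, each in a unit cube. Then $\lambda=\sum t_i\pi_i$, where each $\pi_i$ is a probability measure in a unit cube and $\sum t_i(1-t_i)\le M$.

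Call $i$ fractional if $0<t_i<1$. A *move* replaces two fractional weights $(t_i,t_j)$ by $(t_i+\xi,t_j-\xi)$. Here $\xi$ has mean zero and takes the two extreme values that keep both weights in $[0,1]$. At least one index then stops being fractional.

For $n=0,1,2,\dots$, perform moves within the cubes of side $2^n$ until each contains at most one fractional index. At the end none is left, because the mass is an integer. For each $i$ of final weight $1$, sample a point from $\pi_i$ independently.

The weights are martingales, and the products $t_it_j$ with $i\ne j$ are supermartingales. This gives $\mathbb EY=\lambda$ and (i).

If two probability measures $\pi,\pi'$ lie in one cube of side $2^n$, then $\|\pi-\pi'\|_a^2\le C\min(1,4^n/a^2)$. Hence $\|\pi-\pi'\|_{>\alpha}^2\le C\alpha^{-d}2^{n\sigma}$. The increments $\xi(\pi_i-\pi_j)$ are orthogonal, so their contributions to (ii) add.

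Each move lowers the mean of $\sum t_i(1-t_i)$ by $2\mathbb E\xi^2$. Thus the levels with $2^n\le\eta^{-1/d}$ contribute at most $C\alpha^{-d}\eta^{-\sigma/d}M$. A level $n\ge1$ has at most $C|\Omega|2^{-nd}$ moves. Since $\sigma<d$, the remaining levels contribute at most $C\alpha^{-d}|\Omega|\eta^{1-\sigma/d}$. The final sampling contributes at most $C\alpha^{-d}\int f$. ∎

### 3.2 Screening

**Lemma 3.** *For every large integer $R$ there is a random set $Y$ of exactly $R^d$ points in $Q=[0,R]^d$ with $\mathbb EY=1_Q\,dx$ and*
$$J(Y)\le R^d\big(e(R)+CR^{-c}\big).$$

*Proof.* We turn a small fraction of a nearly optimal process into a fluid, use the fluid to cancel long-wave fluctuations, and round the result. Put
$$\eta=R^{-\delta_0},\qquad t=\eta^{1/4},\qquad r=\eta^2R .$$
The small number $\delta_0>0$ is fixed in Step 1, and $\alpha\in(0,1]$ is fixed in Step 4.

Take $Z$ with $W_R(Z)\le e(R)+\eta$, and write $p,v,\Sigma$ for its data. Then
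$$\int_0^1p(a)\frac{da}{a^{s+1}}+\int_1^Rv(a)\frac{da}{a^{s+1}}\le C.$$
The function $p$ increases and $a^{-d}v(a)$ decreases. Therefore $v\le C$ on $(0,1]$ and $v(a)\le Ca^s$ on $[1,R]$. Since $\Sigma(B_{1/a})\le e^\pi a^{-d}v(a)$, we get
$$\Sigma(B_u)\le C(u^{d-s}+u^d)\qquad(u\ge1/R). \tag{8}$$

Choose $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1-\eta$ and $|\nabla^n\chi|\le C_n(\eta R)^{-n}$. We require $\chi=0$ within distance $\eta R$ of $\partial Q$, and $\chi=1-\eta$ at points of $Q$ farther than $3\eta R$ from $\partial Q$.

Fix a smooth even probability density $\varphi$ supported in $B_{1/(d+1)}$ with $\hat\varphi\ge0$. Define $\psi\in C_c^\infty$, supported in $B_1$, by
$$1-\hat\psi=h:=(1-\hat\varphi)^{d+1}.$$
Then $0\le h(\xi)\le\min(1,C|\xi|^{2d+2})$. With $\psi_r=r^{-d}\psi(\cdot/r)$, set
$$\nu_0=\chi\,(Z-dx),\qquad U=\psi_r*\nu_0,\qquad\nu=\nu_0-U\,dx .$$
The measure $\nu$ is supported in $Q$, has total mass zero, and satisfies $\mathbb E\nu=0$.

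*Step 1: $U$ is small.* For a multi-index $|j|\le d$, the value $r^{|j|}\partial^jU(x)$ is the integral against $Z-dx$ of a function $f$ with $|\hat f(\xi)|\le C_n(1+r|\xi|)^{-n}$ for all $n$. By (4) and (8), its second moment is at most $Cr^{-\min(d,d-s)}$. Apply Sobolev's inequality on $O(\eta^{-2d})$ cubes of side $r$ covering $Q$. This gives
$$\mathbb E\sup|U|^2\le C\eta^{-2d}r^{-\min(d,d-s)}\le\eta^4, \tag{9}$$
provided $\delta_0=\delta_0(s,d)$ is small enough.

*Step 2: the energy of $\nu$.* Put
$$m_{A,B}(\xi)=\int_A^Ba^{d-s-1}e^{-\pi a^2|\xi|^2}da,\qquad H(\xi)=m_{\alpha,\infty}(\xi)\,h(r\xi)^2 .$$
By Plancherel's theorem and (4),
$$\mathbb E\|\nu\|_{>\alpha}^2=\int\Sigma(d\xi)\int H(\xi+\zeta)|\hat\chi(\zeta)|^2d\zeta. \tag{10}$$
Since $m_{0,\infty}(\xi)=C|\xi|^{s-d}$, we have $H(\xi)\le Cr^{d-s}\min(1,r|\xi|)$. We claim that
$$H(\xi+\zeta)\le(1+Ct)\,m_{(1-t)\alpha,R}(\xi)\quad\text{if }|\zeta|\le t\max(|\xi|,t/r). \tag{11}$$

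If $|\xi|<t/r$, the left side is at most $Ctr^{d-s}$, while the right side is at least $m_{r/2,r}(\xi)\ge cr^{d-s}$. If $|\xi|\ge t/r$, then
$$H(\xi+\zeta)\le m_{\alpha,\infty}((1-t)\xi)=(1-t)^{s-d}m_{(1-t)\alpha,\infty}(\xi).$$
In this case $R|\xi|\ge t^{-7}$, so
$$m_{R,\infty}(\xi)\le Ce^{-R^2|\xi|^2}m_{R/2,\infty}(\xi)\le t\,m_{(1-t)\alpha,\infty}(\xi).$$
This proves (11).

For the other values of $\zeta$, use $\int_{|\zeta|>u}|\hat\chi|^2\le C_nR^d(\eta Ru)^{-n}$. At $u=t\max(|\xi|,t/r)$ we have $\eta Ru\ge\frac12t^{-2}(1+|\xi|)$. By (8), these $\zeta$ contribute at most $C_nR^dr^{d-s}t^{2n}$ to (10). This is at most $\eta R^d$ for a large fixed $n$.

Using $\int|\hat\chi|^2\le R^d$ and the bounds on $v$, we conclude that
$$R^{-d}\,\mathbb E\|\nu\|_{>\alpha}^2\le(1+Ct)\int_{(1-t)\alpha}^Rv\frac{da}{a^{s+1}}+\eta\le\int_\alpha^Rv\frac{da}{a^{s+1}}+Ct\alpha^{-d}. \tag{12}$$

*Step 3: positivity.* The measure
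$$\lambda_0=1_Q\,dx+\nu=\chi Z+(1_Q-\chi-U)\,dx$$
has mass $R^d$, and it is positive when $\sup|U|\le\eta$. Let $\mathcal B$ be the union of the event $\{\sup|U|>\eta\}$ and an independent event of probability $\eta$. By (9),
$$\eta\le\mathbb P(\mathcal B)\le2\eta,\qquad \sup\big|\mathbb E[U\mid\mathcal B]\big|\le\eta.$$

Define $\lambda=\lambda_0$ off $\mathcal B$ and $\lambda=\mathbb E[\lambda_0\mid\mathcal B]$ on $\mathcal B$. Then $\lambda$ is always positive, has mass $R^d$, and has mean $1_Q\,dx$. Jensen's inequality gives $\mathbb E\|\lambda-1_Q\|_{>\alpha}^2\le\mathbb E\|\nu\|_{>\alpha}^2$.

Off $\mathcal B$, the continuous part of $\lambda$ has density at most $2$. On $\mathcal B$, all of $\lambda$ has a density, which is at most $2+1/\mathbb P(\mathcal B)$. Since $\int_Q(1-\chi)\le C\eta R^d$, the quantity $M$ of Lemma 2 satisfies $\mathbb EM\le C\eta R^d$.

*Step 4: rounding.* Given $\lambda$, take $Y$ from Lemma 2. By orthogonality and (ii),
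$$\mathbb E\|Y-1_Q\|_{>\alpha}^2\le\mathbb E\|\nu\|_{>\alpha}^2+C\alpha^{-d}\eta^{1-\sigma/d}R^d .$$
By (i) and the density bounds of Step 3,
$$\mathbb E\sum_{x\ne y\in Y}K_\alpha\le R^d\Big(\int_0^\alpha p\frac{da}{a^{s+1}}+C\alpha^{d-s}\Big).$$
Insert these bounds and (12) into (7), and use $p=v-1+a^d$. The result is
$$R^{-d}J(Y)\le W_R(Z)+C\alpha^{d-s}+C\alpha^{-d}\big(\eta^{1/4}+\eta^{1-\sigma/d}\big).$$
Take $\alpha$ to be a sufficiently small positive power of $\eta$. ∎

### 3.3 Comparison with the sphere

**Proposition 4.** *If $R$ is a large integer and $L\ge R^{2d+8}$, then $|w_N-e(R)|\le CR^{-c}$.*

*Proof.* Let $T=\sqrt L$. We use charts with $D=\sqrt{d+1}\,T$, so that $\tau\le C/L$.

*Lower bound.* Let $X$ be a process on $S_L$. Fill the cubes of the grid $T\mathbb Z^d$ with translates of independent copies of $\Phi^{-1}(X)\cap[0,T)^d$. A random shift and a random orthogonal map turn this into a process $Z$ on $\mathbb R^d$. Treating pairs in the same cube and in different cubes separately gives
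$$p_Z(a)\le p_X(\mu a)+Ca^{d+1}/T,\qquad\mu=1+C\tau .$$

Put $G(A)=\int_0^A(a^d-1_{a>1})a^{-s-1}da$. By (5) and $\beta_L\le\beta_\infty$,
$$\int_0^{\mu R}p_X\frac{da}{a^{s+1}}\le W(X)+G(\mu R).$$
Therefore
$$e(R)+G(R)\le\int_0^Rp_Z\frac{da}{a^{s+1}}\le\mu^s\big(W(X)+G(\mu R)\big)+\frac{CR^{d+3}}T .$$
It follows that $W(X)\ge e(R)-CR^{d+3}/T\ge e(R)-C/R$.

*Upper bound.* Take a cubic grid of side $T$ in $\mathbb R^{d+1}$. By averaging, we can shift it so that the part of $S_L$ within $2\sqrt d\,R$ of its walls has volume at most $CNR/T$. In each cell meeting $S_L$, choose a chart centred in the cell. Keep those images of cubes of the grid $R\mathbb Z^d$ that lie inside the cell. The uncovered set $\Omega_0\subset S_L$ has integer volume, at most $CNR/T$.

Place in each retained cube the image of a copy of the set from Lemma 3. On $\Omega_0$, apply Lemma 2 to $1_{\Omega_0}dx$. Make all these pieces $Y_i$ independent. Their union $Y$ has exactly $N$ points. Each piece has uniform mean density, so the cross terms cancel and
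$$N\,\mathbb EW(Y)=\sum_iJ(Y_i).$$

By (7) and Lemma 2, with $\alpha=1$ and $\eta=R/T$, the piece in $\Omega_0$ contributes at most $CN(R/T)^{1-\sigma/d}$.

A chart changes $K(r)$ by $O(\tau r^{-s})$, and $r^{-s}\le C(K(r)+CR^2)$ for $r\le\sqrt d\,R$. So it changes the value of $J$ for one cube by $O(\tau R^{2d+2})$. Altogether,
$$w_N\le e(R)+CR^{-c}+C(R/T)^{1-\sigma/d}+C\tau R^{d+2}.\qquad∎$$

Take $R=\lfloor L^{1/(2d+8)}\rfloor$. Proposition 4 gives $|w_N-w_{N'}|\le CR^{-c}$ for all $N'\ge N$. By (6), Theorem A follows. We also obtain $\lim_N w_N=\lim_R e(R)$.

## 4. Proof of Theorem B

Now let $d\le s<d+2$ and $k(r)=r^{-s}$. Define
$$E(Y)=\sum_{x\ne y\in Y}k(|x-y|),\qquad b_L=\int_1^\infty k\,d\beta_L,\qquad w_N=\frac1N\min_{Y\subset S_L,\ \#Y=N}E(Y)-b_L .$$
Thus $\mathcal E_s(N)=NL^s(w_N+b_L)$.

For $s<d$ one has $\int_0^\infty r^{-s}d\beta_L=V_sNL^{-s}$. Subtract the integral over $(0,1)$, continue analytically in $s$, and use (2). This gives
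$$b_L=\begin{cases}V_sNL^{-s}+\omega'/(s-d)+O(L^{-2}),&s>d,\\ \omega'\log L+\omega V^*+O(L^{-2}),&s=d.\end{cases}$$
It therefore suffices to prove, for some $w$, that
$$w_N=w+O(L^{-\theta+C\varepsilon}). \tag{13}$$
Then $C_{s,d}=w+\omega'/(s-d)$ for $s>d$, and $C_{d,d}=w$.

**Lemma 5.** *For every finite $Y\subset S_L$,*
$$N(w_N+b_L)\le E(Y)+C(N-\#Y)_+\log L.$$
*In particular, a minimizer $X$ satisfies $\int k\,d\rho_X\le C\log L$.*

*Proof.* Deleting points lowers $E$. If $\#Y<N$, the points at distance at least $c$ from $Y$ form a set of volume at least $N/2$. The mean of $\sum_{y\in Y}k(|x-y|)$ over this set is at most $C\log L$. So we can add points one at a time, each at cost $C\log L$. For the last claim take $Y=\emptyset$. ∎

**Lemma 6.** *Let $q(r)$ be a completely monotone function of $r^2$ tending to $0$ at infinity. Every process $X$ on $S_L$ satisfies*
$$\int q\,d\rho_X\ge\int_1^\infty q\,d\beta_L-Cq(1).$$

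*Proof.* By Bernstein's theorem $q$ is a positive mixture of the $g_a$, so we may assume $q=g_a$. For $a>1$, use (5) and $1\le e^\pi g_a(1)$. For $a\le1\le r$ we have $g_a(r)\le g_a(1)e^{-\pi(r^2-1)}$, so the right side is negative when $C$ is large. ∎

**Proposition 7.** *If $N/2\le N'\le2N$, then $w_N\le w_{N'}+CL^{-\theta+C\varepsilon}$.*

Exchanging $N$ and $N'$ and summing over dyadic ranges then gives (13), and hence Theorem B.

*Proof.* Let $X$ be a minimizing process on $S_{L'}$, where $\omega L'^d=N'$, and let $\rho=\rho_X$. Put
$$\ell=L^\theta,\qquad D=\ell L^\varepsilon,\qquad\tau=(D/L)^2,\qquad\gamma(r)=e^{-r/\ell}.$$

*Random cells.* Cut $\mathbb R^{d+1}$ by an isometry-invariant Poisson process of hyperplanes, normalized so that on average $r/\ell$ of them meet a segment of length $r$. Two points at distance $r$ lie in the same cell with probability $\gamma(r)$.

Write $\mathcal C(x)$ for the cell of $x$. A hyperplane that meets $[x,y]$ and misses $B(y,u)$ separates $x$ from that ball. Hence
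$$\mathbb P\big(\mathcal C(x)\cap B(y,u)\ne\emptyset\big)\le e^{-(|x-y|-Cu)/\ell}. \tag{14}$$
Cover $\partial B(x,D/2)$ by boundedly many balls of radius $cD$. Since cells are convex, (14) gives $\mathbb P(\operatorname{diam}\mathcal C(x)>D)\le Ce^{-cL^\varepsilon}$.

For each cell $\mathcal C$ of diameter at most $D$ that meets $S_L$, take a chart $\Phi$ of $S_L$ centred in $\mathcal C$, a chart $\Phi'$ of $S_{L'}$, and an independent copy $X_{\mathcal C}$ of $X$. Put
$$Y_{\mathcal C}=\mathcal C\cap\Phi\big(\Phi'^{-1}(X_{\mathcal C})\big).$$
Given the cells, these sets are independent and have intensity one on $\mathcal C\cap S_L$. Form $Y$ from their union by deleting every point within distance $1$ of a point in another cell.

*Number of points.* The mean number of deleted points is at most $N\int_0^1(1-\gamma)\,d\beta_L\le CN/\ell$.

Let $n_i$ be the numbers of points of $X$ in the ambient unit cubes. Lemma 5 gives $\sum n_i^2\le CN\log L$. Using $2n_in_j\le n_i^2+n_j^2$, we obtain $\rho((0,2D])\le CD^d\log L$. By (3), the conditional variance of $\sum\#Y_{\mathcal C}$ is therefore at most $CND^d\log L$. Thus
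$$\mathbb E(N-\#Y)_+\le CN\big(\ell^{-1}+(D/L)^{d/2}\log L\big). \tag{15}$$

*Energy.* Pairs from different cells contribute at most $N\int_1^\infty q\,d\beta_L$ to $\mathbb EE(Y)$, where $q=k(1-\gamma)$.

For pairs in the same cell, condition on the cells, apply (3) to $X_{\mathcal C}$, and use Lemma 1 for both charts. Their contribution is at most
$$(1+C\tau)\int_{S_L}dx\int_0^{2D}k(r)\,\rho(dr)\operatorname*{avg}_{|y-x|=r}1\{\mathcal C(x)\cap B(y,C\tau r)\ne\emptyset\}.$$
By (14), its mean is at most $N(1+C\tau L^\varepsilon)\int k\gamma\,d\rho$.

The function $q(r)=\ell^{-1}\int_0^1r^{1-s}e^{-ur/\ell}du$ is completely monotone in $r^2$, and $q(1)\le1/\ell$. Lemma 6 gives
$$\int k\gamma\,d\rho=w_{N'}+b_{L'}-\int q\,d\rho\le w_{N'}+\int_1^\infty k\gamma\,d\beta_{L'}+\frac C\ell .$$
By (2), replacing $\beta_{L'}$ by $\beta_L$ here costs $O(\ell^2/L^2)$. Adding the two contributions,
$$N^{-1}\mathbb EE(Y)\le w_{N'}+b_L+C/\ell+C\tau L^\varepsilon\log L .$$
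Together with (15) and Lemma 5, this yields
$$w_N\le w_{N'}+CL^{C\varepsilon}\big(\ell^{-1}+(\ell/L)^2+(\ell/L)^{d/2}\big).$$
By the choice of $\theta$, each term in the bracket is at most $L^{-\theta}$. ∎

## 5. Proof of Theorem C

Let $d\in\{2,8,24\}$. We use the following result.

**Sharp Gaussian bounds** ([CKMRV] for $d=8,24$; [O1] for $d=2$). *For every $a>0$ there is a real radial Schwartz function $f$ on $\mathbb R^d$ with*
$$f\le g_a,\qquad\hat f\ge0,\qquad\hat f(0)-f(0)=p_\Lambda(a)=\sum_{n\in\Lambda\setminus0}g_a(|n|).$$

### 5.1 The range $s<d$

By (4), every process $Z$ on $\mathbb R^d$ satisfies $p_Z(a)\ge\int f\,d\rho_Z\ge p_\Lambda(a)$. Hence $e(R)=W_R(\Lambda)$, and the sequence $w_N$ of Section 3 converges to
$$\int_0^1p_\Lambda\frac{da}{a^{s+1}}+\int_1^\infty v_\Lambda\frac{da}{a^{s+1}}+\frac1{s-d}=c_s\zeta_\Lambda(s)+\frac1s .$$
This identity holds for $s>d$ by termwise integration, and elsewhere by analytic continuation. Now (6) gives $C_{s,d}=\zeta_\Lambda(s)$ for $s\ne0$. It also gives $C_{0,d}=\lim_{s\to0}c_s(\zeta_\Lambda(s)+1)=\zeta_\Lambda'(0)$.

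From now on $d\le s<d+2$, and the notation is that of Section 4. It remains to prove
$$w_N=\zeta^*(s)+O(L^{-1+C\varepsilon}). \tag{16}$$
Put $\ell=\sqrt L$. Fix a smooth $\kappa:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

### 5.2 The lower bound in (16)

Let $X$ be a minimizing process on $S_L$. Let $Z=\Phi^{-1}(X)$, for a chart with $D=\ell L^\varepsilon$. Let $\psi(x)$ be the positive multiple of $g_\ell(|x|)\kappa(2|x|/D)$ with $\int\psi^2=1$. Put $\gamma=\psi*\psi$ and $\gamma_0=g_{\sqrt2\ell}$. Then $\gamma$ is supported in $B_{2D}$, and
$$0\le1-\gamma(z)\le C|z|^2/L,\qquad\gamma=\gamma_0+O(L^{-10}).$$

Let $\nu=\psi\,(Z-dx)$. Since $\hat f\ge0$,
$$0\le\mathbb E\iint f(x-y)\,d\nu\,d\nu=f(0)+\mathbb E\sum_{x\ne y\in Z}\psi(x)\psi(y)f(x-y)-\int f\gamma .$$
Using $f\le g_a$, we obtain
$$p_\Lambda(a)\le\mathbb E\sum_{x\ne y\in Z}\psi(x)\psi(y)g_a(|x-y|)+\int_{\mathbb R^d} g_a(1-\gamma).$$
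For $s>d$, integrate against $c_s^{-1}a^{-s-1}da$ and subtract $\int_{|z|>1}k=\omega'/(s-d)$:
$$\zeta^*(s)\le\mathbb E\sum_{x\ne y\in Z}\psi(x)\psi(y)k(|x-y|)+\int_{|z|<1}k(1-\gamma)-\int_{|z|>1}k\gamma .$$
This inequality did not use the minimality of $X$. Keeping $X$ fixed, it extends to $s=d$ by continuity.

The middle term is $O(1/L)$, since $s<d+2$. We have $\|\psi\|_1\|\nabla\psi\|_\infty\le C/\ell$. So, by (3) and Lemma 1, the first term is at most
$$(1+C\tau)\int k\,(\gamma+C\tau D/\ell)\,d\rho_X .$$
Lemma 5 and $\beta_L\le\beta_\infty$ now give
$$\zeta^*(s)\le\int k\gamma_0\,d\rho_X-\int_1^\infty k\gamma_0\,d\beta_L+CL^{-1+4\varepsilon}.$$

Because $s\ge2$, the function
$$q(r)=k(1-\gamma_0)=\frac{\pi}{2L}\int_0^1r^{2-s}e^{-\pi ur^2/2L}\,du$$
is completely monotone in $r^2$, with $q(1)\le C/L$. By Lemma 6, the difference of the two integrals above is at most $w_N+C/L$. This proves the lower bound.

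### 5.3 The upper bound in (16)

We construct a slightly deformed lattice whose defects lie near the equator and near a set of codimension two. Put $R=L^\varepsilon$, and write $A\lesssim B$ for $A\le CR^CB$.

*Step 1: a map to the torus.* We treat the two closed hemispheres separately and independently. On each, fix a smooth orthonormal frame, scaled from a fixed frame on the unit hemisphere. Differentials are written as matrices in this frame.

Let $z$ range over a maximal $\ell$-separated subset of the hemisphere. Take cutoffs $0\le\chi_z\le1$, equal to $1$ on $B(z,\ell)$ and supported in $B(z,2\ell)$, with $|\nabla^n\chi_z|\le C_n\ell^{-n}$. Let $\phi_z$ be the inverse Lambert chart at $z$ with $D\phi_z(z)=I$. Since $\ell/L=1/\ell$, on $B(z,2\ell)$ we have
$$D\phi_z=I+O(1/\ell),\qquad\det D\phi_z=1,\qquad|\nabla^n\phi_z|\le C_n\ell^{-n}\quad(n\ge2). \tag{17}$$

Let $m_1,\dots,m_d$ be a basis of the dual lattice of $\Lambda$. Let $\xi_{z,j}$ be independent and uniform in the complex unit disc. Put
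$$F_j=\sum_z\xi_{z,j}\,\chi_z\,e^{2\pi i\,m_j\cdot\phi_z}.$$
Where no $F_j$ vanishes, define $u$ with values in $\mathbb R^d/\Lambda$ by $e^{2\pi i\,m_j\cdot u}=F_j/|F_j|$.

By (17), on $B(z,\ell)$ the function $F_je^{-2\pi i\,m_j\cdot\phi_z}$ has $n$-th derivatives $O_n(\ell^{-n})$. Its argument is $2\pi m_j\cdot(u-\phi_z)$. So, with $\lambda_0=\ell\min_j|F_j|\le C\ell$,
$$|Du-I|\le C/\lambda_0,\qquad|\nabla^nu|\le C_n\lambda_0^{-n}\quad(n\ge2). \tag{18}$$

Let $\lambda(x)$ be the minimum of $\lambda_0(x)$ and the distance from $x$ to the equator. It is $C$-Lipschitz on $S_L$. Let $\vartheta$ be the indicator of $\{\lambda>3R^2\}$, mollified at scale $R$. Then $\vartheta=0$ where $\lambda\le2R^2$, and $\vartheta=1$ where $\lambda\ge4R^2$. Put
$$T=\vartheta\operatorname{tr}(Du-I),\qquad\Theta=\int_{S_L}(1+\lambda)^{-2}dx .$$

*Step 2: the defects are rare.* We claim that
$$\mathbb E\Theta+\mathbb E\Big|\int T\Big|\lesssim N/L. \tag{19}$$

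At each $x$ some $\chi_z(x)$ equals $1$, so $\mathbb P(|F_j(x)|\le t)\le t^2$. Hence
$$\mathbb P(\lambda_0(x)\le t)\le d\,t^2/L, \tag{20}$$
which gives $\mathbb E\Theta\le CN(\log L)/L$.

For fixed $x$, the variables $\xi'_z=\xi_{z,j}e^{2\pi i\,m_j\cdot\phi_z(x)}$ are again independent and uniform in the disc. We have
$$2\pi\,m_j\cdot du=\operatorname{Im}\sum_z\frac{\xi'_z}{F_j}\big(d\chi_z+2\pi i\,\chi_z\,m_j\cdot d\phi_z\big).$$
The means $\mathbb E(\xi_z'/F_j)$ are bounded and independent of $j$. They are real, by symmetry under complex conjugation. Thus $\mathbb E\,Du=\sum_zt_zD\phi_z$, with $t_z=\chi_z\mathbb E(\xi'_z/F_j)$ and $\sum t_z=1$.

The first two relations in (17) imply $\operatorname{tr}(D\phi_z-I)=O(1/L)$. So $\mathbb E\operatorname{tr}(Du-I)=O(1/L)$. At distance more than $4R^2$ from the equator, inserting $\vartheta$ changes this mean by at most
$$C\,\mathbb E\big[\lambda_0^{-1}1_{\lambda_0<4R^2}\big]\le CR^2/L,$$
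by (18) and (20). The remaining strip has volume $O(NR^2/L)$, and $|T|\le C$ everywhere. Hence $|\mathbb E\int T|\lesssim N/L$.

Finally, $T(x)$ and $T(x')$ are independent when $|x-x'|>C\ell$, and $T^2\le C(1+\lambda)^{-2}$. Since $d\ge2$,
$$\operatorname{Var}\int T\le C\ell^d\,\mathbb E\Theta\lesssim\ell^dN/L\le C(N/L)^2 .$$
This proves (19).

*Step 3: the configuration.* Let $y_0$ be uniform in $\mathbb R^d/\Lambda$ and independent of everything else. Put
$$Y=\{x:\ u(x)=y_0,\ \lambda(x)>R^2\},\qquad\varrho=\vartheta\det Du .$$
By the area formula, the mean over $y_0$ of $\sum_{x\in Y}\vartheta(x)G(x)$ is $\int G\varrho$, for any bounded $G$ not depending on $y_0$. By (18),
$$|\varrho-1-T|+(\varrho-1)^2\lesssim(1+\lambda)^{-2}. \tag{21}$$

On the ball of radius $3R$ about a point with $\lambda>R^2$, the map $u$ lifts to a uniformly bi-Lipschitz map into $\mathbb R^d$. So $Y$ is $c$-separated, and each point contributes at most $C\log L$ to $E(Y)$. The number of points of $Y$ with $\vartheta<1$ is at most $C|\{\lambda<5R^2\}|\lesssim\Theta$. Therefore
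$$E(Y)-\sum_{x\ne y\in Y}\vartheta(x)\vartheta(y)k(|x-y|)\lesssim\Theta .$$
Split $k=k_1+k_2$, where $k_1(r)=k(r)\kappa(r/R)$.

*Short range.* For a matrix $A$ near $I$, let $P(A)=\sum_{n\in\Lambda\setminus0}k_1(|A^{-1}n|)$. Fix $x\in Y$ and expand $u$ to second order in normal coordinates at $x$, using (18). The other points $y\in Y$ within distance $2R$ correspond to distinct $n\in\Lambda\setminus0$, and
$$|x-y|=|Du(x)^{-1}n|+O\big(R^3\lambda(x)^{-2}\big).$$
Hence
$$\sum_{y\in Y\setminus\{x\}}k_1(|x-y|)-P(Du(x))\lesssim\lambda(x)^{-2}.$$

The automorphism group of $\Lambda$ acts irreducibly on $\mathbb R^d$. So $\sum n\otimes n$ over each shell of $\Lambda$ is a scalar matrix, and
$$|P(A)-P(I)-a_R\operatorname{tr}(A-I)|\lesssim|A-I|^2$$
for some number $a_R$, with $|a_R|+P(I)\lesssim1$. Now average over $y_0$ and use (21). The short-range energy exceeds $NP(I)$ by at most $CR^C(\Theta+|\int T|)$.

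*Long range.* Suppose $G$ is supported in a ball of radius $R$ and $|\nabla^nG|\le C_nR^{-n}$ for all $n\ge 0$. If this ball meets the support of $\vartheta$, then $\lambda>R^2$ on it. By (18), the function $(\vartheta G)\circ u^{-1}$ on $\mathbb R^d$ satisfies derivative bounds of the same form. Poisson summation over $y_0+\Lambda$ gives
$$\sum_{y\in Y}\vartheta(y)G(y)=\int G\varrho+O(L^{-10}).$$
Using a partition of unity at scale $R$, we deduce, uniformly in $x$,
$$\sum_{y\in Y}\vartheta(y)k_2(|x-y|)=\int k_2(|x-y|)\varrho(y)\,dy+O(L^{-9}),\qquad\#Y\ge\int\varrho-CNL^{-10}.$$

Let $B=\int k_2\,d\beta_L\le C\log L$. Up to $O(NL^{-9})$, the mean over $y_0$ of the long-range energy is
$$\iint k_2(|x-y|)\varrho(x)\varrho(y)\,dx\,dy\le NB+2B\int(\varrho-1)+B\int(\varrho-1)^2 .$$

*Step 4: conclusion.* By (19) and (21), the estimates of Step 3 give
$$\mathbb EE(Y)-N\big(P(I)+B\big)\lesssim N/L,\qquad\mathbb E(N-\#Y)_+\lesssim N/L .$$
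By Lemma 5, $w_N\le P(I)+B-b_L+CL^{-1+C\varepsilon}$. By (2),
$$P(I)+B-b_L=\sum_{n\in\Lambda\setminus0}k_1(|n|)-\int_{|z|>1}k_1(|z|)\,dz+O(R^2/L^2).$$

For $s>d$, the difference on the right equals
$$\zeta^*(s)-\Big(\sum_{n\in\Lambda} k_2(|n|)-\int_{\mathbb R^d} k_2\Big).$$
By Poisson summation the bracket is $O_j(R^{-j})$ for every $j$, uniformly as $s\downarrow d$. So the difference is $\zeta^*(s)+O(1/L)$, and by continuity this also holds at $s=d$. This proves (16) and Theorem C. ∎
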